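\documentclass{amsart}
\usepackage{amssymb,amsmath}

\def\Zbb{{\mathbb Z}}
\def\Qbb{{\mathbb Q}}
\def\Pbb{{\mathbb P}}
\def\zl{{\mathbb Z}_\ell}
\def\ql{{\mathbb Q}_\ell}
\def\fl{{\mathbb F}_\ell}
\def\Ac{{\mathcal A}}
\def\Gc{{\mathcal G}}
\def\Kc{{\mathcal K}}
\def\Oc{{\mathcal O}}
\def\Pc{{\mathcal P}}
\def\Tc{{\mathcal T}}
\def\Uc{{\mathcal U}}
\def\mfk{{\mathfrak m}}
\def\qfk{{\mathfrak q}}
\def\Qfk{{\mathfrak Q}}
\def\tfk{{\mathfrak t}}
\def\ufk{{\mathfrak u}}
\def\Gal{{\rm Gal}}
\def\Ext{{\rm Ext}}
\def\End{{\rm End}}
\def\gr{{\rm gr}}
\def\ord{{\rm ord}}
\def\hpb{\hfill $\Box$}

\title{On Ihara's question over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}


\begin{abstract}
Let $\ell$ be a prime and let $K$ be a number field containing $\mu_{2\ell}$. Let $S$ be a finite set of primes of $K$ containing those above $\ell$. The $\ell$-adic realizations of mixed Tate motives over the $S$-integers cut out a subfield of the maximal pro-$\ell$ extension $K_S$ of $K$ unramified outside $S$. We show that the two fields are equal once sufficiently many primes of degree one have been added to $S$. Thus $\Gal(K_S/K)$ embeds into the motivic Galois group. This answers the motivic form of Ihara's question for every such $K$ and every $\ell$, with finitely many auxiliary primes. Nothing is assumed about class numbers or Iwasawa invariants. The proof rests on the moments of Galois cocycles with values in measures.
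\end{abstract}

\maketitle

\tableofcontents

\setcounter{section}{-1}
\section{Introduction}

\noindent{\bf 0.0 Review of results}
The action of $G_\Qbb$ on the pro-$\ell$ fundamental group of $\Pbb^1_{\bar\Qbb}\setminus\{0,1,\infty\}$ cuts out a pro-$\ell$ extension of $\Qbb(\mu_{\ell^\infty})$ unramified outside $\ell$. Ihara asked whether it is the maximal one (see \cite{I} and \cite{AI}). In \cite{W} Wojtkowiak writes the coefficients of this action as moments of measures $K_r(\overrightarrow{10})(\sigma)$ on $(\zl)^r$. In his language the question is whether these measures determine $\sigma$ on the whole maximal extension.

By Brown's theorem \cite{B}, Ihara's field is the field cut out by the $\ell$-adic realizations of all mixed Tate motives over $\Zbb$. In this form the question can be asked over any number field.

\medskip

Let $K$ be a number field containing $\mu_{2\ell}$ and let $S$ be a finite set of primes of $K$ containing those above $\ell$. Let $K_S$ be the maximal pro-$\ell$ extension of $K$ unramified outside $S$. Let
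\[
\Omega_S\subset K_S
\]
be the field cut out by the mixed Tate motives over the $S$-integers. We prove the following result (Theorem 6.1).

\medskip

{\it For every $\ell$, $K$ and $S$ there is a finite set $T_0$ of primes of degree one such that
\begin{equation}\label{eq:main}
\Omega_{S\cup T}=K_{S\cup T}
\end{equation}
for every finite set $T\supset T_0$ of primes of degree one.}

\medskip

The primes of degree one have density one. If one admits the algebraic independence of $\ell$-adic logarithms of algebraic numbers, a proof of which has been announced in \cite{O}, then \eqref{eq:main} holds for every finite $T\supset T_0$. This is the only conditional statement in the paper.

The equality \eqref{eq:main} says that the map from $\Gal(K_{S\cup T}/K)$ to its weighted completion, defined by Hain and Matsumoto in \cite{HM}, is injective. It follows that $K_{S\cup T}$ is a tower of $\zl$-extensions, that every finite $\ell$-primary module over its Galois group occurs in the reduction of a mixed Tate lattice, and that the centralizer of every non-trivial element is procyclic (Corollary 6.2).

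\medskip

For odd regular primes Sharifi \cite{Sh} deduced a positive answer to Ihara's question from the Deligne--Ihara conjecture, which was then proved in \cite{HM} and \cite{B}. His argument uses the freeness of the Galois group. Ishii \cite{Is} obtained a conditional analogue over imaginary quadratic fields, in a situation where the group has one relation. For a general $K$ the group has many relations, and it is not even known that the cyclotomic $\mu$-invariant vanishes. We know of no earlier published result in this generality.

Two limits of the theorem should be stated. We do not prove that $T_0$ can be taken empty, so we do not settle Ihara's original question for irregular primes. Nor do we show that the fundamental group of a single curve suffices to cut out $\Omega_{S\cup T}$.

\medskip

The proof has three steps. The first one reverses the point of view of \cite{W}. We start from an arbitrary Galois cocycle with values in measures on a mixed Tate $\ell$-adic Lie group, and we observe that its moments are mixed Tate. So it is enough to have many such cocycles (Section 1). We show that there are enough of them if a certain variety, defined by Hilbert symbols of $S$-units, has codimension at least two (Section 2). In the second step we choose auxiliary primes which force this codimension (Section 3). In the third step we show that further primes can be added one at a time (Sections 4 and 5). Here we use an integral formula of the same shape as \cite[Theorem 2.5]{W}.

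Several ideas come from elsewhere. The link between pseudo-nullity and the absence of torsion in $\ell$-ramified Iwasawa modules goes back to Jannsen \cite{J} and McCallum \cite{M}. Cup products were used to prove pseudo-nullity by McCallum and Sharifi (see \cite{MS} and \cite{Sh2}). Auxiliary primes with prescribed linking numbers were used by Labute \cite{La} and Schmidt \cite{Sc} to control cohomological dimension. The rank argument in Proposition 5.4 is in the spirit of Jaulent \cite{Ja}.

\bigskip

\noindent{\bf 0.1 Notations and conventions}
The prime $\ell$ and the number field $K\supset\mu_{2\ell}$ are fixed. The field $K$ is totally imaginary and we set
\[
r_2:=[K:\Qbb]/2\geq 1 .
\]
The letter $S$, with or without an index, stands for a finite set of finite primes of $K$ containing all primes above $\ell$. We write $\Oc_S$ for the ring of $S$-integers, $h_S$ for its class number and
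\[
G_S:=\Gal(K_S/K).
\]
This is a finitely presented pro-$\ell$ group. The cyclotomic character $\chi$ maps it into the torsion-free group $1+2\ell\zl$. A prime has degree one if its residue field is a prime field.

Subgroups, commutator subgroups and powers of ideals are always closed. Homomorphisms, cocycles and representations are continuous. We set $k:=\bar{\mathbb F}_\ell$ and we fix an isomorphism $\mu_\ell\simeq\fl$. Our reference for Galois cohomology and class field theory is \cite{NSW}.

\bigskip

\noindent{\bf 0.2 Mixed Tate modules}
A {\it mixed Tate module} over $\Oc_S$ is a finite dimensional $\ql$-representation $V$ of $G_K$, unramified outside $S$, with a finite decreasing stable filtration $(V^n)_{n\in\Zbb}$ such that $V^n/V^{n+1}$ is a sum of copies of $\ql(n)$. We call $V$ {\it effective} if $V=V^0$. The image of $G_K$ in $GL(V)$ is pro-$\ell$, so $V$ is a representation of $G_S$. Mixed Tate modules are stable under sums, tensor products, duals and subquotients. We define
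\[
N_S\subset G_S
\]
as the intersection of their kernels, and $\Omega_S$ as the fixed field of $N_S$.

The following known results are not needed before Section 4. We have
\begin{equation}\label{eq:soule}
H^2(\Oc_S,\ql(n))=0\quad{\rm for}\quad n\geq 2
\end{equation}
(see \cite{So} and \cite{HM}). The Tannakian group $\Ac_S$ of mixed Tate modules is an extension of ${\mathbb G}_m$ by a pro-unipotent group. The Lie algebra $\ufk_S$ of the latter is the completion of a free graded Lie algebra, whose generators of degree $n\geq1$ are dual to $H^1(\Oc_S,\ql(n))$ (see \cite{HM}). The group $N_S$ is the kernel of $G_S\to\Ac_S(\ql)$.

The $\ell$-adic realization identifies $\Ac_S$ with the Tannakian group of mixed Tate motives over $\Oc_S$, with scalars extended to $\ql$ (see \cite{HM} and \cite{DG}). Hence $\Omega_S$ is the field described in 0.0.

\bigskip

\noindent{\bf 0.3 Measures}
By a measure on a profinite set $X$ we mean an element of $\zl[[X]]$. If $X=\Gc$ is a profinite group, $V$ is a representation of $\Gc$, $v\in V$ and $\xi\in V^*$, then every measure $\mu$ on $\Gc$ acts on $V$ and
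\begin{equation}\label{eq:moment}
\xi(\mu\cdot v)=\int_\Gc \xi(gv)\,d\mu(g).
\end{equation}

\medskip

\noindent{\bf Lemma 0.3.1.} Let $\Pc$ be a $\ql$-algebra of continuous functions on $X$ which contains the constants and separates points. Then $\Pc$ is dense in the space of all continuous functions. If $\mu$ is a non-zero measure on $X^r$, then
\[
\int_{X^r}f_1(x_1)\ldots f_r(x_r)\,d\mu\neq0
\]
for some $f_1,\ldots,f_r\in\Pc$.

\medskip

\noindent{\bf Proof.} The first statement is the $\ell$-adic Stone--Weierstrass theorem \cite{K}. The second one follows on applying it to $\Pc^{\otimes r}$ and $X^r$. \hpb

\section{Cocycles with values in measures}

In this section $G:=G_S$ and $N:=N_S$. We reduce the equality $N=1$ to the vanishing of certain $\Ext$ groups.

A {\it Tate quotient} of $G$ is the image $\Gc$ of $G$ in $GL(V\oplus\ql(1))$, where $V$ is a mixed Tate module. It is a compact $\ell$-adic Lie group through which $\chi$ factors. Twisting $V$ does not change $\Gc$, so we may take $V$ effective. We set
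\[
\Lambda(\Gc):=\zl[[\Gc]] .
\]
This ring is noetherian, and $G$ acts on it by left multiplication. The kernels of the Tate quotients form a filtered family whose intersection is $N$.

\medskip

\noindent{\bf Lemma 1.1.} Let $\Gc$ be a Tate quotient. Every cocycle $c:G\to\Lambda(\Gc)$ vanishes on $N$.

\medskip

\noindent{\bf Proof.} Let $V$ be an effective mixed Tate module on which $G$ acts through $\Gc$. For $v\in V(1)$ the cocycle $\sigma\mapsto c(\sigma)\cdot v$ defines an extension
\[
0\to V(1)\to E\to\ql\to0 .
\]
Only positive twists occur in $V(1)$, so $E$ is a mixed Tate module. Hence $c(\sigma)\cdot v=0$ for $\sigma\in N$. By \eqref{eq:moment} we get
\[
\int_\Gc f\,\chi\;dc(\sigma)=0
\]
for every matrix coefficient $f$ of $V$. As $V$ varies, these functions $f$ form an algebra which contains the constants and separates the points of $\Gc$. Lemma 0.3.1 gives $\chi\cdot c(\sigma)=0$, and therefore $c(\sigma)=0$. \hpb

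\medskip

We fix a minimal presentation of $G$ with generators $g_1,\ldots,g_d$ and relations $\rho_1,\ldots,\rho_r$. Let
\[
A:=\big(\partial\rho_j/\partial g_b\big)
\]
be the $r\times d$ matrix of Fox derivatives, with entries in $\zl[[G]]$. For any quotient $\Gc$ of $G$ we let $A$ act on columns and we define the right module
\[
M(\Gc):=\Lambda(\Gc)^r/A\,\Lambda(\Gc)^d .
\]
If $\Delta$ is a normal subgroup of $\Gc$, then $M(\Gc/\Delta)$ is the module of $\Delta$-coinvariants of $M(\Gc)$.

\medskip

\noindent{\bf Proposition 1.2.} Let $\Gc_0$ be a Tate quotient. Assume that
\[
\Ext^1_{\Lambda(\Gc)}\big(M(\Gc),\Lambda(\Gc)\big)=0
\]
for every Tate quotient $\Gc$ through which $G\to\Gc_0$ factors. Then $N=1$.

\medskip

\noindent{\bf Proof.} Let $\Gc=G/H$ be such a quotient and let $\Lambda:=\Lambda(\Gc)$. Let $I_G$ be the augmentation ideal of $\zl[[G]]$. The left module
\[
Y:=\Lambda\otimes_{\zl[[G]]}I_G
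\]
is the cokernel of the map $\Lambda^r\to\Lambda^d$ given by $A$ acting on rows. The map $h\mapsto 1\otimes(h-1)$ embeds $H/[H,H]$ into $Y$ (see \cite[Chapter V, \S6]{NSW}).

Choose a matrix $B$ such that
\[
\Lambda^m\overset{B}{\longrightarrow}\Lambda^d\overset{A}{\longrightarrow}\Lambda^r\to M(\Gc)\to0
\]
is exact. By assumption the dual complex is exact at $\Lambda^d$. Hence $B$ induces an injective map of left modules $\beta:Y\to\Lambda^m$. The function
\[
c(\sigma):=\beta\big(1\otimes(\sigma-1)\big)
\]
is a cocycle, and its restriction to $H$ has kernel $[H,H]$. We have $N\subset H$, so Lemma 1.1 gives $N\subset[H,H]$.

Let $U$ be an open normal subgroup of $G$. By compactness we can choose $H$ inside $NU$. Then $N\subset[N,N]U$. As $U$ is arbitrary, we get $N=[N,N]$. A pro-$\ell$ group with this property is trivial. \hpb

\section{The Kummer tower of $S$-units}

In this section we assume that $\ell$ does not divide $h_S$. We give a condition on Hilbert symbols which implies the hypothesis of Proposition 1.2.

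Let us set
\[
W_S:=\Oc_S^\times\otimes k,\qquad V_v:=K_v^\times\otimes k,\qquad V_S:=\bigoplus_{v\in S}V_v .
\]
We write these spaces additively, and $x_v$ is the image of $x$ in $V_v$. We have $\dim V_v\geq2$, with equality if $v\nmid\ell$, and
\begin{equation}\label{eq:dim}
\dim W_S=|S|+r_2,\qquad \dim V_S=2|S|+2r_2 .
\end{equation}
The Hilbert symbol is a non-degenerate form $\langle\;,\;\rangle_v$ on $V_v$. It is alternating, because $-1$ is an $\ell$-th power in $K$. We equip $V_S$ with the sum of these forms.

We shall use the following consequences of class field theory. The space $W_S$ embeds into $V_S$ and is its own orthogonal complement. We have $W_S=H^1(G_S,\fl)\otimes k$, so $d=\dim W_S$. The local invariants embed $H^2(G_S,\fl)\otimes k$ into the hyperplane
\[
k^S_0:=\Big\{(b_v)\in k^S\;\Big|\;\sum_v b_v=0\Big\},
\]
and $x\cup y$ corresponds to $(\langle x,y\rangle_v)_{v\in S}$.

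\medskip

\noindent{\bf Definition 2.1.} We denote by $Z_S$ the set of $x\in W_S$ for which the map
\[
W_S\to k_0^S,\qquad y\mapsto(\langle x,y\rangle_v)_{v\in S}
\]
is not surjective.

\medskip

The set $Z_S$ is Zariski closed. Since $W_S$ is its own orthogonal complement, we have
\begin{equation}\label{eq:Z}
x\in Z_S\iff(\lambda_vx_v)_{v\in S}\in W_S\;\;\text{for some non-constant }\lambda\in k^S .
\end{equation}

Let $\Kc$ be the Galois group over $K$ of the field generated by all $\ell$-power roots of all $S$-units. It is the Tate quotient attached to the sum of the Kummer extensions of $\ql$ by $\ql(1)$ given by generators of $\Oc_S^\times$.

A basis of $\Oc_S^\times$ modulo torsion gives an embedding of $\Kc$ into $(\zl)^{d-1}\rtimes\chi(G_S)$. By Kummer theory $\Kc$ maps onto the Frattini quotient $(\fl)^d$ of this group, so the embedding is an isomorphism. Hence $\Kc$ is uniform of dimension $d$. Therefore, for the filtration by powers of the augmentation ideal $J$, we have
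\[
\gr\,\fl[[\Kc]]=\fl[X_1,\ldots,X_d],
\]
where $X_a$ is the class of $g_a-1$ (see \cite[Chapter 7]{DDMS}).

For a uniform group $\Uc$ we denote by $\Uc_n$ the subgroup of $\ell^n$-th powers. We set $\bar M(\Gc):=M(\Gc)/\ell M(\Gc)$.

\medskip

\noindent{\bf Lemma 2.2.} If $Z_S$ has codimension at least two in $W_S$, then
\[
\dim\bar M(\Kc/\Kc_n)=O(\ell^{n(d-2)}).
\]

\medskip

\noindent{\bf Proof.} Let $\xi_1,\ldots,\xi_d$ be the basis of $H^1(G_S,\fl)$ dual to the generators. The presentation is minimal, so the Magnus expansion of $\rho_j$ modulo $\ell$ has the form $1+\sum c_{jab}X_aX_b+\ldots$ in non-commuting variables. Up to a common sign, $c_{jab}$ is the value of $\xi_a\cup\xi_b$ on $\rho_j$ (see \cite[(3.9.13)]{NSW}). Hence the entries of $A$ in $\fl[[\Kc]]$ lie in $J$, and their linear parts form the matrix
\[
A_1:=\Big(\sum_a c_{jab}X_a\Big)_{j,b}.
\]
The value of $A_1$ at $x\in W_S$ is, up to sign, the matrix of the cup product with $x$. It is surjective if $x\notin Z_S$.

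The module $\gr\,\bar M(\Kc)$ is a quotient of the cokernel of $A_1$. So it is supported on $Z_S$, and
\[
\dim\bar M(\Kc)/\bar M(\Kc)J^n=O(n^{d-2}).
\]
The ring $\gr\,\fl[\Kc/\Kc_n]$ is commutative and generated by the $X_a$, which satisfy $X_a^{\ell^n}=0$. Hence $J^{d\ell^n}$ kills $\bar M(\Kc/\Kc_n)$. The lemma follows. \hpb

\medskip

\noindent{\bf Theorem 2.3.} Assume that $\ell\nmid h_S$ and that $Z_S$ is empty or has codimension at least two in $W_S$. Then $N_S=1$.

\medskip

\noindent{\bf Proof.} We apply Proposition 1.2 with $\Gc_0=\Kc$. Let $\Gc$ be a Tate quotient above $\Kc$ and let $\delta$ be its dimension. Choose an open normal uniform subgroup $\Uc$ of $\Gc$ such that $[\Uc,\Uc]\subset\Uc_2$. Let $\Uc'_n$ be the image of $\Uc_n$ in $\Kc$. There is a constant $c$ such that
\[
\Kc_{n+c}\subset\Uc'_n\subset\Kc_n
\]
for all $n$. Hence the kernel $\Delta_n$ of $\Gc/\Uc_n\to\Kc/\Uc'_n$ has order $O(\ell^{n(\delta-d)})$. Nakayama's lemma for the local ring $\fl[\Delta_n]$ and Lemma 2.2 give
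\begin{equation}\label{eq:growth}
\dim\bar M(\Gc/\Uc_n)\leq|\Delta_n|\cdot\dim\bar M(\Kc/\Uc'_n)=O(\ell^{n(\delta-2)}).
\end{equation}

We view $M:=M(\Gc)$ as a finitely generated module over $R:=\Lambda(\Uc)$. Let $\mfk$ be the maximal ideal of $R$. For $u\in\Uc$ we have $u^{\ell^n}-1\equiv(u-1)^{\ell^n}$ modulo $\ell$. So $M/(\ell M+M\mfk^{\ell^n})$ is a quotient of $\bar M(\Gc/\Uc_n)$, and \eqref{eq:growth} gives
\[
\dim M/(\ell M+M\mfk^n)=O(n^{\delta-2}).
\]
The module $M/M\mfk^n$ is killed by $\ell^n$, hence its length is $O(n^{\delta-1})$.

For the $\mfk$-adic filtration, $\gr\,R$ is a commutative polynomial ring over $\fl$ in $\delta+1$ variables (see \cite[\S3]{V}). We have just seen that $\gr\,M$ has dimension at most $\delta-1$. Therefore $\Ext^1_{\gr R}(\gr\,M,\gr\,R)=0$. The group $\Ext^1_R(M,R)$ has a separated filtration whose graded group is a subquotient of this one, so it vanishes as well. Finally
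\[
\Ext^1_{\Lambda(\Gc)}(M,\Lambda(\Gc))\simeq\Ext^1_R(M,R),
\]
because $\Uc$ is open in $\Gc$ (see \cite[Lemma 2.3]{J}). \hpb

\section{Auxiliary primes}

In this section we enlarge $S$ so that Theorem 2.3 applies. The new primes will be indexed by the vertices and the edges of a complete graph.

\medskip

\noindent{\bf Lemma 3.1.} Let $w\in\prod_{v\in S}K_v^\times/K_v^{\times\ell}$. There are a prime $\qfk\notin S$ of degree one and an $(S\cup\{\qfk\})$-unit $u$ such that $\ord_\qfk(u)=1$ and such that the image of $u$ in the above product is $w$.

\medskip

\noindent{\bf Proof.} The quotient of the id\`ele group by
\[
K^\times\cdot K_\infty^\times\cdot\prod_{v\in S}K_v^{\times\ell}\cdot\prod_{v\notin S}\Oc_v^\times
\]
is finite. By the Chebotarev theorem the class of $w^{-1}$ contains a uniformizer $\pi_\qfk$ at some prime $\qfk\notin S$ of degree one. We take for $u$ the factor in $K^\times$ of the id\`ele $\pi_\qfk w$. \hpb

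\medskip

We first add to $S$ primes of degree one to get a set $S_1$ with $\ell\nmid h_{S_1}$. Let
\[
m:=3\dim V_{S_1} .
\]
Let $w_1,\ldots,w_m$ be a basis of $\prod_{v\in S_1}K_v^\times/K_v^{\times\ell}$ repeated three times. Any $m-2$ of these vectors span $V_{S_1}$.

By Lemma 3.1 we choose distinct primes $\qfk_1,\ldots,\qfk_m$ and $(S_1\cup\{\qfk_i\})$-units $u_i$ such that $u_i$ has valuation $1$ at $\qfk_i$ and image $w_i$ at $S_1$. We set
\[
S_2:=S_1\cup\{\qfk_1,\ldots,\qfk_m\}.
\]
We shorten the index $\qfk_i$ to $i$. Let $t_i$ be the linear form on $V_i$ given by the valuation. Let $\nu_i\in V_i$ be the class of a unit such that
\[
\langle\nu_i,y\rangle_i=t_i(y)\quad{\rm for\ all}\quad y\in V_i .
\]

Next we run through the pairs $e=\{i,j\}\subset\{1,\ldots,m\}$, $i\neq j$, in any order. For each of them we apply Lemma 3.1 to the set of all primes chosen so far. We get a new prime $\qfk_e$ and an element $u_e$ of valuation $1$ at $\qfk_e$. We require that $u_e$ has image $\nu_i$ at $\qfk_i$, image $\nu_j$ at $\qfk_j$, and trivial image at all other primes chosen so far, including those of $S_1$. We set
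\[
S_0:=S_2\cup\{\qfk_e\}_e ,
\]
and we define $t_e$ and $\nu_e$ at $\qfk_e$ as above. Every $x\in W_{S_0}$ has a unique decomposition
\[
x=x'+\sum_e t_e(x)u_e,\qquad x'\in W_{S_2}.
\]
We have $t_i(x)=t_i(x')$, and $x_v=x'_v$ for $v\in S_1$. For $e=\{i,j\}$ we set
\[
s_e:=t_i+t_j .
\]

\medskip

\noindent{\bf Lemma 3.2.} For $x\in W_{S_0}$ we have
\[
x_i=x_i'+\Big(\sum_{e\ni i}t_e(x)\Big)\nu_i\quad{\rm and}\quad x_e=t_e(x)\,u_e+s_e(x)\,\nu_e .
\]

\medskip

\noindent{\bf Proof.} The first formula holds by construction. Let $f$ be a pair which comes after $e$. Then $u_f$ is trivial at $\qfk_e$ and at $S_1$, and units pair trivially at primes not dividing $\ell$. So the reciprocity law for $u_e$ and $u_f$ reduces to $\langle u_e,u_f\rangle_f=0$. This means that $u_e$ is trivial at $\qfk_f$.

Thus $u_e$ is trivial at all primes of $S_0$ other than $\qfk_i$, $\qfk_j$ and $\qfk_e$. The reciprocity law for $x$ and $u_e$ now reads
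\[
\langle x,u_e\rangle_e-t_i(x)-t_j(x)=0 .
\]
Since $u_e,\nu_e$ is a basis of $V_e$ and $\langle\nu_e,u_e\rangle_e=1$, this is the second formula. \hpb

\medskip

\noindent{\bf Proposition 3.3.} The set $Z_{S_0}$ has codimension at least two in $W_{S_0}$.

\medskip

\noindent{\bf Proof.} By the choice of the $w_i$ and by Lemma 3.2, the map $W_{S_0}\to V_v$ is surjective for each $v\in S_0$. The linear forms $t_1,\ldots,t_m$ and the forms $s_e$ are pairwise non-proportional. After removing a subset of codimension at least two, we may therefore consider only those $x\in Z_{S_0}$ such that
\begin{enumerate}
\item[a)] $x_v\neq0$ for all $v\in S_0$;
\item[b)] at most one of the numbers $t_i(x)$, $s_e(x)$ is zero.
\end{enumerate}
For such an $x$, by \eqref{eq:Z} there is $y\in W_{S_0}$ with
\begin{equation}\label{eq:y}
y\notin kx\quad{\rm and}\quad y_v\in kx_v\;\;{\rm for\ all}\;\;v\in S_0 .
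\end{equation}

\smallskip

{\it Step 1. The vector $(t_i(y))_i$ is not a multiple of $(t_i(x))_i$.}

Otherwise, after subtracting a multiple of $x$, we have $t_i(y)=0$ for all $i$. Then $s_e(y)=0$ for all $e$. By \eqref{eq:y} and Lemma 3.2 we get $y_i=0$ whenever $t_i(x)\neq0$, and $t_e(y)=0$ whenever $s_e(x)\neq0$. Moreover $y'\in W_{S_1}$.

Condition b) now shows that $y'_i=0$ for at least $m-2$ indices $i$. For these indices the reciprocity law for $y'$ and $u_i$ says that $y'$ is orthogonal to $w_i$ in $V_{S_1}$. Hence $y'=0$.

As $y\neq0$, it remains that $y=t_e(y)u_e$ for a pair $e$ with $s_e(x)=0$. But then all $t_i(x)$ are non-zero by b). For $i\in e$ we get $0=y_i=t_e(y)\nu_i$. So $y=0$, a contradiction.

\smallskip

{\it Step 2. The number of parameters.}

Let us fix $x'$. The vector $y'$ lies in
\[
P:=\{z\in W_{S_2}\mid z_v\in kx'_v\;\;{\rm for\ all}\;\;v\in S_1\}.
\]
The map $W_{S_2}\to V_{S_1}$ is surjective. So \eqref{eq:dim} gives
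\[
\dim P=(|S_1|+r_2+m)-(2|S_1|+2r_2)+|S_1|=m-r_2 .
\]
By Step 1, $y'$ defines a point of the projective space $\Pbb(P/kx')$. Its dimension is
\begin{equation}\label{eq:param}
m-r_2-2\leq m-3 .
\end{equation}

\smallskip

{\it Step 3. The number of equations.}

Let us also fix this point. We count the conditions which \eqref{eq:y} imposes on the remaining coordinates $t_e(x)$ of $x$. By Lemma 3.2, for each $i$ we have
\begin{equation}\label{eq:vertex}
0=\langle x,y\rangle_i=\langle x',y'\rangle_i+\sum_{e\ni i}\big(t_e(x)t_i(y)-t_e(y)t_i(x)\big).
\end{equation}
Let us set
\[
p_{ij}:=t_i(x)t_j(y)-t_j(x)t_i(y).
\]
If $e=\{i,j\}$ and $s_e(x)\neq0$, then \eqref{eq:y} at $\qfk_e$ gives $t_e(y)=t_e(x)s_e(y)/s_e(x)$. The term of $e$ in \eqref{eq:vertex} becomes
\[
-\frac{p_{ij}}{s_e(x)}\,t_e(x).
\]
Up to a common factor, the numbers $p_{ij}$ and $\langle x',y'\rangle_i$ depend only on $x'$ and on the fixed point of $\Pbb(P/kx')$.

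Let $\Gamma$ be the graph whose vertices are the $i$ with $t_i(x)\neq0$ and whose edges are the pairs with $p_{ij}\neq0$. Two vertices are joined exactly when their ratios $t_i(y)/t_i(x)$ differ. If $t_i(x)=0$, then $t_i(y)=0$ by \eqref{eq:y}. So Step 1 shows that there are at least two different ratios. Hence $\Gamma$ is connected. We recall that the oriented incidence matrix of a connected graph with $n$ vertices has rank $n-1$ over any field. There are three cases.

\smallskip

i) None of the numbers in b) is zero. Then \eqref{eq:vertex} is a system of affine equations in the $t_e(x)$. Since $p_{ji}=-p_{ij}$, its non-zero columns are non-zero multiples of the columns of the incidence matrix of $\Gamma$. Its rank is $m-1$.

ii) One of the $t_i(x)$ is zero. The same description holds, but $\Gamma$ has $m-1$ vertices. The rank is $m-2$.

iii) We have $s_e(x)=0$ for one pair $e=\{i,j\}$. Then $s_e(y)=0$ by \eqref{eq:y}. We replace the equations of $i$ and $j$ by their sum, in which the two terms of $e$ cancel. The new system corresponds to the connected graph obtained from $\Gamma$ by identifying $i$ and $j$. The rank is $m-2$.

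\smallskip

Now let the point of $\Pbb(P/kx')$ vary. By \eqref{eq:param}, for fixed $x'$ the possible vectors $(t_e(x))_e$ lie in a set of codimension at least $2$ in case i), and at least $1$ in cases ii) and iii). In the last two cases $x'$ itself lies in a finite union of hyperplanes. This proves the proposition. \hpb

\section{Adding one prime}

In this section we pass from $S$ to $S':=S\cup\{\qfk\}$, where $\qfk\notin S$. We set $G:=G_S$ and $G':=G_{S'}$, and we denote by $\Tc$ the kernel of $G'\to G$. We fix a place of $\bar K$ above $\qfk$. Let $\varphi\in G$ be its Frobenius element and let $D$ be the subgroup generated by $\varphi$. Let $\tau\in\Tc$ be the image of a generator of the pro-$\ell$ inertia group $\zl(1)$ of this place.

The group $\Tc$ is generated by the conjugates of $\tau$, and $\varphi$ acts on the class of $\tau$ in $\Tc^{ab}$ as multiplication by $\chi(\varphi)$. So we have a surjection
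\begin{equation}\label{eq:theta}
\theta:\zl[[G/D]]\to\Tc^{ab},\qquad\theta(gD):=\chi(g)^{-1}\cdot g(\tau).
\end{equation}
Let $\Pc$ be the set of functions on $G/D$ of the form
\[
f(gD)=\xi(gv),
\]
where $V$ is an effective mixed Tate module over $\Oc_S$, $v\in V^D$ and $\xi\in V^*$. Sums and tensor products show that $\Pc$ is an algebra. It contains the constants.

\medskip

\noindent{\bf Lemma 4.1.} For every $f\in\Pc$ there is an algebraic homomorphism $\psi_f$ from the kernel of $\Ac_{S'}\to\Ac_S$ to ${\mathbb G}_a$ whose pullback to $\Tc$ satisfies
\[
\psi_f(\theta(\mu))=\int_{G/D}f\,d\mu .
\]

\medskip

\noindent{\bf Proof.} Let $f$ be given by $V$, $v$ and $\xi$. We have the localization sequence
\[
H^1(\Oc_{S'},V(1))\to V^D\to H^2(\Oc_S,V(1))\to H^2(\Oc_{S'},V(1)).
\]
The last map is injective. Indeed, by \eqref{eq:soule} the group $H^2(\Oc_S,V(1))$ embeds into $H^2(\Oc_S,(V/V^1)(1))$, and $H^2(\Oc_S,\ql(1))$ is detected by the local invariants at $S$.

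Hence there is a cocycle $c$ with values in $V(1)$, unramified outside $S'$, such that $c(\tau)=v$. The corresponding extension of $\ql$ by $V(1)$ is a mixed Tate module over $\Oc_{S'}$. The kernel of $\Ac_{S'}\to\Ac_S$ acts trivially on $V(1)$ and on $\ql$. So it acts on the extension through an algebraic homomorphism to $V(1)$, which extends the restriction of $c$ to $\Tc$. This restriction is equivariant, hence it sends $\theta(gD)$ to $gv$. We compose with $\xi$. \hpb

\medskip

\noindent{\bf Proposition 4.2.} Assume that $N_S=1$ and that $D$ is the centralizer of $\varphi$ in $G_S$. Then $N_{S'}=1$.

\medskip

\noindent{\bf Proof.} We first show that $\Pc$ separates the points of $G/D$. Let $g\in G$ fix $V^D$ pointwise for every effective $V$. Let $(E,\rho)$ be any mixed Tate module over $\Oc_S$. The endomorphisms of $E$ which preserve the filtration form the effective module $\End(E)^0$. It contains the $D$-invariant vector $\rho(\varphi)$. So $\rho(g)$ commutes with $\rho(\varphi)$. Since $N_S=1$, the element $g$ commutes with $\varphi$, and hence $g\in D$.

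We have $N_{S'}\subset\Tc$, again because $N_S=1$. Let $\sigma\in\Tc$ and $\sigma\neq1$. We must show that $\sigma\notin N_{S'}$. Let $I$ be the augmentation ideal of $\zl[[\Tc]]$. The intersection of its powers is zero, so
\[
\sigma-1\in I^n\setminus I^{n+1}
\]
for some $n\geq1$. The map $\theta$ and multiplication give a surjection
\[
\zl[[(G/D)^n]]\to I^n/I^{n+1}.
\]
Let $\mu$ be a measure which is mapped to the class of $\sigma-1$. Then $\mu\neq0$. Choose $f_1,\ldots,f_n\in\Pc$ for $\mu$ as in Lemma 0.3.1.

Let $\tfk$ be the Lie algebra of the kernel of $\Ac_{S'}\to\Ac_S$. It is a graded ideal of $\ufk_{S'}$. By the Shirshov--Witt theorem it is the completion of a free Lie algebra on homogeneous generators. Each $\psi_{f_i}$ gives a linear form on $\tfk$, which vanishes on brackets and in large degrees. We send each free generator $X$ of $\tfk$ to the matrix
\[
\sum_{i=1}^n\psi_{f_i}(X)\,E_{i,i+1}
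\]
of size $n+1$. This defines an algebraic representation of the kernel by unipotent matrices. Let $\rho$ be its pullback to $\Tc$. Then $\rho$ is trivial on $N_{S'}$, and its entries just above the diagonal are $\psi_{f_1},\ldots,\psi_{f_n}$.

The extension of $\rho$ to $\zl[[\Tc]]$ kills $I^{n+1}$. The upper right entry of the image of $(h_1-1)\ldots(h_n-1)$ is $\psi_{f_1}(h_1)\ldots\psi_{f_n}(h_n)$. By Lemma 4.1 and continuity we get
\[
\rho(\sigma)_{1,n+1}=\int_{(G/D)^n}f_1(x_1)\ldots f_n(x_n)\,d\mu\neq0 .
\]
Therefore $\sigma\notin N_{S'}$. \hpb

\section{Centralizers of Frobenius elements}

In this section we verify the second assumption of Proposition 4.2. We keep the notation $G$, $\qfk$, $\varphi$, $D$, and we denote by $\Qfk$ the chosen place of $K_S$ above $\qfk$. Notice that if $g$ commutes with $\varphi$, then $\varphi$ is also the Frobenius element of $g\Qfk$.

\medskip

\noindent{\bf Lemma 5.1.} Assume that $N_S=1$. Let $\sigma\in G$ and $\chi(\sigma)\neq1$. Then $\chi$ is injective on the centralizer of $\sigma$.

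\medskip

\noindent{\bf Proof.} Let $g$ commute with $\sigma$ and let $\chi(g)=1$. For a mixed Tate module $(E,\rho)$, the element $\rho(g)-1$ lies in $\End(E)^1$ and is fixed by $\sigma$. The eigenvalues of $\sigma$ on this space are of the form $\chi(\sigma)^n$ with $n\geq1$. None of them is $1$. So $\rho(g)=1$ for all $E$, and $g=1$. \hpb

\medskip

\noindent{\bf Lemma 5.2.} Let $L$ be a number field. Let $\qfk_0$ and $\qfk_1$ be primes of $L$, not above $\ell$, with the same Frobenius element in every $\zl$-extension of $L$. Let $\alpha$ generate a positive power of $\qfk_0\qfk_1^{-1}$. Then $\log_\ell\alpha$ lies in the $\ql$-span of $\log_\ell\Oc_L^\times$ in $L\otimes\ql$.

\medskip

\noindent{\bf Proof.} Let $\tilde L$ be the compositum of the $\zl$-extensions of $L$. Class field theory identifies $\Gal(\tilde L/L)\otimes\ql$ with the quotient of $L\otimes\ql$ by this span. Up to sign, the Artin symbol of the ideal $(\alpha)$ is the class of $\log_\ell\alpha$. By assumption this symbol is trivial. \hpb

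\medskip

\noindent{\bf Proposition 5.3.} Assume that $N_S=1$ and that $\qfk$ has degree one. Then $D$ is the centralizer of $\varphi$.

\medskip

\noindent{\bf Proof.} Let $q$ be the rational prime below $\qfk$. Then $\chi(\varphi)=q\in1+2\ell\zl$. So $\chi(D)=1+\ell^a\zl$ with $\ell^a\geq3$, and $q$ splits completely in the CM field $L:=\Qbb(\mu_{\ell^a})$.

Suppose that $g\notin D$ commutes with $\varphi$. By Lemma 5.1 we have $\chi(g)\notin\chi(D)$. Hence $\Qfk$ and $g\Qfk$ lie above different primes $\qfk_0$ and $\qfk_1$ of $L$. Every $\zl$-extension of $L$ is contained in $K_S$, and in it both primes have Frobenius element $\varphi$.

Let $\alpha$ be as in Lemma 5.2. Complex conjugation fixes $\log_\ell\Oc_L^\times$, so $\log_\ell(\alpha/\bar\alpha)=0$. Thus $\alpha/\bar\alpha$ is a root of unity, and $\bar\qfk_0=\qfk_0$. This is impossible, because $q$ splits completely in $L$. \hpb

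\medskip

For primes of higher degree we use the following statement, announced in \cite{O}. We treat it as a hypothesis.

\medskip

\noindent$({\rm H}_\ell)$ {\it If $\ell$-adic logarithms of algebraic numbers are linearly independent over $\Qbb$, then they are algebraically independent over $\Qbb$.}

\medskip

\noindent{\bf Proposition 5.4.} Assume $({\rm H}_\ell)$. Then $D$ is the centralizer of $\varphi$ for every $\qfk\notin S$.

\medskip

\noindent{\bf Proof.} Choose two complex conjugations in $G_\Qbb$ which fix different compatible systems of $\ell$-power roots of $\ell$. Their product fixes $\mu_{\ell^\infty}$ and acts on these systems by a non-zero translation. Let $h$ be a positive power of this product which fixes $K$. The roots of $\ell$ lie in $K_S$, so the image of $h$ in $G$ is non-trivial. It is not in $D$, because $\chi(h)=1$.

Suppose that $g\notin D$ commutes with $\varphi$. Choose an open subgroup $U\supset D$ of $G$ which contains neither $g$ nor the image of $h$. Let $L$ be its fixed field. Let $\qfk_0$ and $\qfk_1$ be the primes of $L$ below $\Qfk$ and $g\Qfk$. For $\sigma\in G$, the place $\sigma\Qfk$ lies above $\qfk_0$ only if $\sigma\in U$. In particular $\qfk_0\neq\qfk_1$. Both primes have Frobenius element $\varphi$ in $U^{ab}$. Let $\alpha$ be as in Lemma 5.2.

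Let $\varepsilon_1,\ldots,\varepsilon_n$ be fundamental units of $L$. For a homomorphism $\psi$ from $\bar\Qbb^\times$ to the additive group of a field of characteristic zero, consider the matrix
\[
\big(\psi(\iota\varepsilon_1),\ldots,\psi(\iota\varepsilon_n),\psi(\iota\alpha)\big)_{\iota:L\to\bar\Qbb}.
\]
For $\psi=\log_\ell$ its rank is at most $n$, by Lemma 5.2. Choose a basis, modulo torsion, of the group generated by all $\iota\varepsilon_j$ and $\iota\alpha$. The minors are polynomials, with rational coefficients, in the values of $\psi$ on this basis. The basis consists of $\ell$-adic units, so by $({\rm H}_\ell)$ its $\ell$-adic logarithms are algebraically independent. Hence the rank is at most $n$ for every $\psi$.

Let $c$ be a complex conjugation, let $|\;|$ be the corresponding absolute value of $\bar\Qbb$, and let $\ord$ be any non-Archimedean valuation of $\bar\Qbb$. We take $\psi=\log|\;|$ and then $\psi=\log|\;|+\ord$. The first $n$ columns are the same in both cases. They are linearly independent and invariant under $\iota\mapsto c\iota$. So the last column is invariant as well. By subtraction we get $\ord(c\iota\alpha)=\ord(\iota\alpha)$.

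Thus $c\iota\alpha/\iota\alpha$ is a unit for all $c$ and $\iota$. Since $h$ is a product of complex conjugations, $h\alpha/\alpha$ is a unit. The element $\alpha$ has positive valuation at $\Qfk$, and therefore also at $h\Qfk$. So $h\Qfk$ lies above $\qfk_0$, which contradicts the choice of $U$. \hpb

\section{The field cut out by mixed Tate motives}

We now put the three steps together.

\medskip

\noindent{\bf Theorem 6.1.} Let $\ell$ be a prime, let $K$ be a number field containing $\mu_{2\ell}$, and let $S$ be a finite set of primes of $K$ containing those above $\ell$. There is a finite set $T_0$ of primes of degree one with the following properties.
\begin{enumerate}
\item[i)] We have $\Omega_{S\cup T}=K_{S\cup T}$ for every finite set $T\supset T_0$ of primes of degree one.
\item[ii)] If $({\rm H}_\ell)$ holds, then $\Omega_{S\cup T}=K_{S\cup T}$ for every finite set of primes $T\supset T_0$.
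\end{enumerate}

\medskip

\noindent{\bf Proof.} Let $S_0$ be the set constructed in Section 3 and let $T_0:=S_0\setminus S$. By Proposition 3.3 and Theorem 2.3 we have $N_{S_0}=1$. We add the remaining primes of $T$ one at a time, using Proposition 4.2. At each step its second assumption holds by Proposition 5.3 in case i), and by Proposition 5.4 in case ii). \hpb

\medskip

\noindent{\bf Corollary 6.2.} Let $\Sigma=S\cup T$ be as in Theorem 6.1, i). Then the map $G_\Sigma\to\Ac_\Sigma(\ql)$ is injective, and the following statements hold.
\begin{enumerate}
\item[i)] The field $K_\Sigma$ is the union of a tower $K=L_0\subset L_1\subset\ldots$ of Galois extensions of $K$ with $\Gal(L_{n+1}/L_n)\simeq\zl$.
\item[ii)] Every finite $G_\Sigma$-module killed by $\ell^a$ embeds into $E/\ell^aE$, where $E$ is a stable lattice in a mixed Tate module over $\Oc_\Sigma$.
\item[iii)] The centralizer of every non-trivial element of $G_\Sigma$ is isomorphic to $\zl$.
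\end{enumerate}

\medskip

\noindent{\bf Proof.} The injectivity is the equality $N_\Sigma=1$.

For $n\geq1$ let $G(n)$ be the subgroup of elements of $\ker\chi$ whose logarithm in $\ufk_\Sigma$ has no terms of degree less than $n$. These normal subgroups have trivial intersection, and $G_\Sigma/G(1)\simeq\zl$. The quotient $G(n)/G(n+1)$ is a compact subgroup of a finite dimensional $\ql$-vector space on which $G_\Sigma$ acts by $\chi^n$. So it is a finite sum of copies of $\zl(n)$. Refining the filtration we get i).

A module as in ii) embeds into a finite sum of copies of the module of continuous functions $G_\Sigma\to\Zbb/\ell^a$. Only finitely many functions are involved. The matrix coefficients of mixed Tate modules separate the points of $G_\Sigma$. So by Lemma 0.3.1 each of these functions is the reduction of a matrix coefficient with values in $\zl$. The translates of these coefficients span a mixed Tate module. Its $\zl$-valued elements form a stable lattice $E_0$, and we take for $E$ a sum of copies of $E_0$.

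If $\chi(\sigma)\neq1$, then iii) follows from Lemma 5.1. If $\chi(\sigma)=1$ and $\sigma\neq1$, the same lemma shows that the centralizer of $\sigma$ lies in $\ker\chi$. Commuting elements of the completed free Lie algebra $\ufk_\Sigma$ are proportional. Hence the centralizer is a non-trivial compact subgroup of a line. \hpb

\medskip

\noindent{\bf Remark 6.3.}
\begin{enumerate}
\item[i)] The set $T_0$ is given by finitely many congruence conditions. If $\ell\nmid h_S$, it has $m(m+1)/2$ elements, where $m=6(|S|+r_2)$.
\item[ii)] If $|S|=1$ and $\ell\nmid h_S$, then $Z_S$ is empty and one can take $T_0=\emptyset$. This covers $K=\Qbb(\mu_{\ell^n})$ for odd regular $\ell$, and $K=\Qbb(\mu_{2^n})$ for $\ell=2$ and $n\geq2$.
\item[iii)] Kupers, Rudenko and Sierra \cite{KRS} show that every framed mixed Tate motive over a number field is a linear combination of motivic multiple polylogarithms. The functions which separate the points of $G_\Sigma$ may therefore be viewed as the combinations of $\ell$-adic multiple polylogarithms that are unramified outside $\Sigma$. Our proofs do not use this.
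\end{enumerate}

\begin{thebibliography}{DDMS}

\bibitem[AI]{AI} G. Anderson, Y. Ihara, Pro-$l$ branched coverings of $\Pbb^1$ and higher circular $l$-units, Ann. of Math. 128 (1988), 271--293.

\bibitem[B]{B} F. Brown, Mixed Tate motives over $\Zbb$, Ann. of Math. 175 (2012), 949--976.

\bibitem[DG]{DG} P. Deligne, A. B. Goncharov, Groupes fondamentaux motiviques de Tate mixte, Ann. Sci. \'Ecole Norm. Sup. 38 (2005), 1--56.

\bibitem[DDMS]{DDMS} J. D. Dixon, M. du Sautoy, A. Mann, D. Segal, Analytic pro-$p$ groups, second edition, Cambridge University Press, 1999.

\bibitem[HM]{HM} R. Hain, M. Matsumoto, Weighted completion of Galois groups and Galois actions on the fundamental group of $\Pbb^1-\{0,1,\infty\}$, Compositio Math. 139 (2003), 119--167.

\bibitem[I]{I} Y. Ihara, Profinite braid groups, Galois representations and complex multiplications, Ann. of Math. 123 (1986), 43--106.

\bibitem[Is]{Is} S. Ishii, On the kernels of the pro-$p$ outer Galois representations associated to once-punctured CM elliptic curves, arXiv:2312.04196.

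\bibitem[J]{J} U. Jannsen, Iwasawa modules up to isomorphism, Adv. Stud. Pure Math. 17 (1989), 171--207.

\bibitem[Ja]{Ja} J.-F. Jaulent, Sur l'ind\'ependance $\ell$-adique de nombres alg\'ebriques, J. Number Theory 20 (1985), 149--158.

\bibitem[K]{K} I. Kaplansky, The Weierstrass theorem in fields with valuations, Proc. Amer. Math. Soc. 1 (1950), 356--357.

\bibitem[KRS]{KRS} A. Kupers, D. Rudenko, I. Sierra, Mixed Tate motives over number fields, arXiv:2608.26392.

\bibitem[La]{La} J. Labute, Mild pro-$p$-groups and Galois groups of $p$-extensions of $\Qbb$, J. Reine Angew. Math. 596 (2006), 155--182.

\bibitem[M]{M} W. McCallum, Greenberg's conjecture and units in multiple $\Zbb_p$-extensions, Amer. J. Math. 123 (2001), 909--930.

\bibitem[MS]{MS} W. McCallum, R. Sharifi, A cup product in the Galois cohomology of number fields, Duke Math. J. 120 (2003), 269--310.

\bibitem[NSW]{NSW} J. Neukirch, A. Schmidt, K. Wingberg, Cohomology of number fields, second edition, Springer, 2008.

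\bibitem[O]{O} OpenAI, Algebraic independence of $p$-adic logarithms, preprint, 2026 (as reported in arXiv:2612.29355, \S3).

\bibitem[Sc]{Sc} A. Schmidt, \"Uber Pro-$p$-Fundamentalgruppen markierter arithmetischer Kurven, J. Reine Angew. Math. 640 (2010), 203--235.

\bibitem[Sh]{Sh} R. Sharifi, Relationships between conjectures on the structure of pro-$p$ Galois groups unramified outside $p$, Proc. Sympos. Pure Math. 70 (2002), 275--284.

\bibitem[Sh2]{Sh2} R. Sharifi, Massey products and ideal class groups, J. Reine Angew. Math. 603 (2007), 1--33.

\bibitem[So]{So} C. Soul\'e, On higher $p$-adic regulators, Lecture Notes in Math. 854, Springer, 1981, 372--401.

\bibitem[V]{V} O. Venjakob, On the structure theory of the Iwasawa algebra of a $p$-adic Lie group, J. Eur. Math. Soc. 4 (2002), 271--311.

\bibitem[W]{W} Z. Wojtkowiak, On $\ell$-adic Galois $L$-functions, arXiv preprint, March 2014.

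\end{thebibliography}

\end{document}
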